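# The Larkin–Ovchinnikov law for the depinning threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** An elastic interface over $\mathbb Z^d$ is driven through a smooth, centred Gaussian force field of small amplitude $\varepsilon$. Collective pinning theory predicts a critical driving force of order $\varepsilon^{4/(4-d)}$ for $d\le3$. We prove this prediction, with upper and lower bounds that match up to constants. For $d\ge4$ we show that the critical force is positive but smaller than every power of $\varepsilon$.

## 1. Introduction

Consider the quenched Edwards–Wilkinson equation
$$\dot u_x=\Delta u_x+\varepsilon g_x(u_x)+F,\qquad u_x(0)=0,\qquad x\in\mathbb Z^d, \tag{1}$$
where $\Delta u_x=\sum_{y\sim x}(u_y-u_x)$. The $g_x$ are independent copies of a centred stationary Gaussian process on $\mathbb R$ with $C^2$ paths and covariance $R$. We normalise $R(0)=-R''(0)=1$, which rescaling achieves for any nonconstant process.

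No decay of $R$ is assumed. The model therefore includes random-field disorder, random-bond disorder, and the periodic disorder $g_x(y)=a_x\cos y+b_x\sin y$ of charge-density waves.

Define the pinning and ballistic thresholds
$$F_*=\sup\{F:\ \text{a.s. }\sup_t u_x(t)<\infty\text{ for all }x\},$$
$$F^*=\inf\{F:\ \text{a.s. }\liminf_{t\to\infty}u_x(t)/t>0\text{ for all }x\}.$$
By comparison, $F_*\le F^*$.

On a cube of side $L$ the random force averages to about $\varepsilon L^{-d/2}$, while a unit deformation produces an elastic force $L^{-2}$. Balancing the two, Larkin and Ovchinnikov [LO] and Fukuyama, Lee and Rice [FL, LR] predicted a threshold of order $\varepsilon^{4/(4-d)}$.

**Theorem A.** *Let $d\in\{1,2,3\}$. There are $c,C,\varepsilon_0>0$, depending only on $d$ and $R$, such that for $0<\varepsilon<\varepsilon_0$,*
$$c\,\varepsilon^{4/(4-d)}\le F_*\le F^*\le C\,\varepsilon^{4/(4-d)}.$$

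**Theorem B.** *For small $\varepsilon$,*
$$e^{-C/\varepsilon^2}\le F_*\le F^*\le\begin{cases}e^{-c/\varepsilon},&d=4,\\ e^{-c/\varepsilon^2},&d\ge5.\end{cases}$$

We do not prove $F_*=F^*$, and our two bounds in dimension four do not match.

### Previous results

- **Pinning.** Dirr, Dondl and Scheutzow [DDS] proved $F_*>0$ for obstacles of one sign. Dondl, Jesenko and Scheutzow [DJS] treated media of mean zero in $d=1$, with integer heights or small strong obstacles.
- **Depinning.** Following Coville, Dirr and Luckhaus [CDL], Dondl and Scheutzow proved positive speed at large force, first for $d=1$ [DS1] and then on $\mathbb Z^d$ [DS2]. Bodineau and Teixeira [BT] gave a renormalisation criterion for positive speed.
- **Scaling laws.** Courte, Dondl and Ortiz [CDO] found the order of the threshold for a planar curve among dilute strong obstacles, a different regime from ours. Fischer and Ingmanns [FI] strengthened the ballistic half and survey the field.
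- **Weak disorder.** Fyodorov, Le Doussal, Rosso and Texier [FLRT] used the Kac–Rice formula to bound the threshold in terms of an expected determinant. At a physical level of rigour, they obtained an upper bound of order $\varepsilon^{4/3}$ for $d=1$, leaving the determinant unevaluated for $d\ge2$. The analogous determinant has been computed when the number of components of $u$ tends to infinity [FyL, BBM].

To my knowledge, the lower bound of Theorem A is new in every dimension, and the upper bound is new for $d=2,3$. For $d=1$, the upper bound turns the estimate of [FLRT] into a theorem about almost sure positive speed.

### Method

We start from the key idea of [DS1]. There the dynamics is replaced by a static inequality valid for *all* interfaces at once. That inequality is proved by a first-moment bound in which interfaces are enumerated through their discrete Laplacians.

The enumeration in [DS1] costs entropy of order one per site. We need order one per cube of side $\varepsilon^{-2/(4-d)}$. We achieve this by counting only stable equilibria, with the Kac–Rice formula as in [FLRT], and proving a new determinant inequality (Section 3). This gives depinning (Section 4).

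The same enumeration also gives pinning (Section 5). It shows that the lowest supersolution has a nearly admissible lower competitor in most cubes. Minimality then truncates a Gaussian variable, which biases the force on the interface.

## 2. Preliminaries

Unless stated otherwise, constants $c,C$ depend only on $d$ and $R$, and $\varepsilon$ is small. We identify the torus $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ with $[-n/2,n/2)^d$ and put $N=n^d$. Here $n$ is a power of two that tends to infinity with $\varepsilon$ fixed.

We write $|\cdot|$ for the Euclidean norm, $e_x$ for the basis vectors, and $\succeq$ for the order on symmetric matrices. For a family $X=(X_x)$ of functions, $X(u)$ is the vector $(X_x(u_x))_x$. A **barrier** for $X$ is a function $v:\mathbb Z^d\to[0,\infty)$ with $\Delta v+X(v)\le0$.

### The dynamics

By Gaussian tail bounds there is a random $\Gamma$, with all moments finite, such that
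$$|g_x(y)|+|g_x'(y)|\le\Gamma\log(2+|x|+|y|).$$
For a large random $C$, the function $e^{Ct}(1+|x|)$ is a strict supersolution of (1), and its negative is a strict subsolution. Hence the periodically extended solutions on tori satisfy $|u_x(t)|\le e^{Ct}(1+|x|)$, uniformly in $n$. We consider solutions of (1) in this growth class.

Take two such solutions whose environments agree within distance $k$ of $x$, and let $T\ge1$. In that region, for $t\le T$, their absolute difference $z$ satisfies
$$\dot z_y\le\sum_{y'\sim y}z_{y'}+C\big(T+\log(2+|y|)\big)z_y.$$
Iterating $k$ times gives
$$z_x(t)\le\frac{(2dT)^k}{k!}\exp\big\{CT\big(T+\log(2+|x|+k)\big)\big\}. \tag{2}$$
This proves convergence of the torus solutions, hence existence, and also uniqueness. Applied to positive parts of differences, it proves comparison. In particular, $u(t)\le v$ for all $t$ whenever $v$ is a barrier for $\varepsilon g+F$.

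### Counting equilibria

Put $\det_+H=\det H$ if $H\succ0$, and $\det_+H=0$ otherwise. This function is continuous and nondecreasing for $\succeq$. For $B\succ0$ let
$$Z(B)=\frac{\mathbb E\det_+(B+\varepsilon D)}{\det B},$$
where $D$ is diagonal with independent standard Gaussian entries.

Let $W_x$ be either $g_x$ or $g_x+\xi_x$, where the $\xi_x$ are standard Gaussians independent of each other and of $g$. For deterministic $B\succ0$ and $f$, consider
$$Bu=\varepsilon W(u)+f.$$
Its solutions are the critical points of the coercive energy
$$\tfrac12\langle u,Bu\rangle-\varepsilon\sum_x\int_0^{u_x}W_x-\langle f,u\rangle.$$
Call a solution **stable** if $B-\varepsilon\operatorname{diag}W'(u)\succeq0$. Local minimisers are stable.

**Lemma 1.** *For $s\in\mathbb R$ and Borel $\Xi\ge0$,*
$$\mathbb E\sum_{u\text{ stable}}\Xi\big(W(u),W(u-s)\big)=\frac{\mathbb E\big[\det_+(B-\varepsilon\operatorname{diag}W'(0))\,\Xi(W(0),W(-s))\big]}{\det B}.$$
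*In particular, for every Borel set $E$,*
$$\mathbb P\big(\exists\text{ stable }u:\ W(u)\in E\big)\le Z(B)\,\mathbb P(W(0)\in E). \tag{3}$$

*Proof.* The Gaussian field $X(u)=Bu-\varepsilon W(u)-f$ is $C^2$, and its one-point covariance is constant and nondegenerate. So almost surely it has no degenerate zero, and its expected weighted number of zeros is
$$\int\mathbb E\big[\,|\det X'(u)|\cdot\text{weight}\mid X(u)=0\big]\,p_{X(u)}(0)\,du.$$
This is the Kac–Rice formula [AW, Theorems 6.2 and 6.4, Proposition 6.5]. Use stationarity of each $W_x$ and substitute $h=(Bu-f)/\varepsilon$. For (3), note that $W'(0)$ is a standard Gaussian vector independent of $W(0)$. ∎

## 3. The number of stable equilibria

### A determinant inequality

**Lemma 2.** *Let $\mathcal F$ be a finite family in $\mathbb R^N$. Suppose every $e_x$ can be written as $\sum_{f\in\mathcal F}c_ff$ with $\sum|c_f|\le\Lambda$. Then for every integer $p\ge1$ and every $H\succ0$,*
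$$\log Z(H)\le e^{5p^2\varepsilon^2\Lambda^2}\,\Psi(H),\qquad\text{where}\quad\Psi(H)=\sum_{f\in\mathcal F}|H^{-1}f|^{2p}.$$

The proof is a maximum principle. Its use of a resolvent potential is in the spirit of [BSS].

*Proof.* Let $U(t,H)=\mathbb E\det_+(H+\varepsilon\sqrt t\,D)$. This is nondecreasing in $H$. For $t>0$ it solves $\partial_tU=\frac{\varepsilon^2}2\sum_x\partial_x^2U$, where $\partial_x=\partial/\partial H_{xx}$.

Put $\theta=5p^2\varepsilon^2\Lambda^2$. For $\delta\in(0,1)$ define
$$V(t,H)=(\det H)^{1+\delta}\exp\{e^{\theta t}\Psi(H)+2\delta N\varepsilon^2\Lambda^2t\}.$$
Write $G=H^{-1}$. With constants depending on the data of the lemma, $U/\det H\le C(1+\|G\|)^N$ and $\Psi\ge c\|G\|^{2p}$. Thus $U/V\to0$ when $\|G\|\to\infty$ or $\det G\to0$. So $U/V$ attains its maximum over $t\in[0,1]$ and $H\succ0$.

Suppose the maximum is attained at $(t,H)$ with $t>0$. Set
$$b=e^{\theta t},\qquad w_f=Gf,\qquad P=bp\sum_f|w_f|^{2p-2}w_fw_f^{\mathsf T}.$$
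Note that $\operatorname{tr}P=bp\Psi$.

*Step 1: a first-order condition.* For $z\in\mathbb R^N$ and $s\ge0$ let $H_s=(H^2+szz^{\mathsf T})^{1/2}$. The square root is operator monotone, so $H_s\succeq H$. Hence $U(t,H_s)\ge U(t,H)$, and maximality gives $V(t,H_s)\ge V(t,H)$. At $s=0$,
$$\frac d{ds}\log\det H_s=\tfrac12|Gz|^2,\qquad\frac d{ds}|H_s^{-1}f|^2=-\langle w_f,Gz\rangle^2.$$
Therefore $\langle Gz,PGz\rangle\le\frac{1+\delta}2|Gz|^2$ for all $z$, so $0\preceq P\preceq I$. In particular $|w_f|\le1$ for every $f$, and consequently
$$G_{xx}\le|Ge_x|\le\Lambda\quad\text{for every }x.$$

*Step 2: second derivatives.* Replacing $H$ by $H+se_xe_x^{\mathsf T}$ multiplies the determinant by $1+sG_{xx}$. It replaces $w_f$ by $w_f-\frac{s}{1+sG_{xx}}w_f(x)Ge_x$. Let
$$\eta_x(r)=b\sum_f|w_f-r\,w_f(x)Ge_x|^{2p}.$$
Expanding to second order, with derivatives of $\eta_x$ taken at $0$, gives
$$\frac{\partial_x^2V}V=\eta_x''+\eta_x'^2+2\delta G_{xx}\eta_x'+\delta(1+\delta)G_{xx}^2\le\eta_x''+2\eta_x'^2+3\delta\Lambda^2.$$
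Since $\eta_x'=-2\langle Pe_x,Ge_x\rangle$, Step 1 gives
$$\sum_x\eta_x'^2\le4\Lambda^2\operatorname{tr}P^2\le4\Lambda^2\operatorname{tr}P=4p\Lambda^2b\Psi.$$
Also,
$$\sum_x\eta_x''\le2p(2p-1)\,b\sum_{f,x}|w_f|^{2p-2}w_f(x)^2|Ge_x|^2\le2p(2p-1)\Lambda^2b\Psi.$$
As $4p^2+6p\le10p^2$, we obtain
$$\frac{\varepsilon^2}2\sum_x\frac{\partial_x^2V}V\le\theta b\Psi+\tfrac32\delta N\varepsilon^2\Lambda^2<\frac{\partial_tV}V.$$
But at the maximum, $\partial_tU/U\ge\partial_tV/V$ and $\partial_x^2U/U\le\partial_x^2V/V$. This contradicts the heat equation for $U$.

The maximum is therefore attained at $t=0$. There
$$\log(U/V)\le\sup_{r>0}\,(\delta N\log r-cr^{2p}),$$
and the right side tends to $0$ as $\delta\to0$. Evaluating $U/V$ at $t=1$ and letting $\delta\to0$ proves the lemma. ∎

### Application to the Laplacian

On $\mathbb T_n$ let $A=-\Delta+\mu$, where $e^{-\sqrt n}\le\mu\le2$. For a length $\ell\ge2$ put
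$$G=(A+\ell^{-2})^{-1}.$$
The eigenvalues of $A$ satisfy $\lambda_k\ge\mu+c|k|^2$, for $k\in\frac{2\pi}n\mathbb Z^d\cap[-\pi,\pi)^d$. Comparison with an integral gives, for large $n$,
$$\sum_k\log\big(1+(\ell^2\lambda_k)^{-2}\big)\le\begin{cases}CN\ell^{-d},&d\le3,\\ CN\ell^{-1},&d\ge4.\end{cases} \tag{4}$$
The term $k=0$ is $O(\sqrt n)$. For $d\ge4$ we used $\log(1+t^{-2})\le Ct^{-1/2}$.

Now let $d\le3$, and let $\ell$ be a power of two. Parseval's identity and $|e^{it}-1|^2\le4|t|^{1/2}$ give
$$|Ge_x|\le C\ell^{2-d/2},\qquad|G(e_x-e_y)|\le C\ell^{2-d/2}(|x-y|/\ell)^{1/4}. \tag{5}$$
Partition $\mathbb T_n$ into $M=N/\ell^d$ dyadic cubes of side $\ell$. Put $\pi_jx=2^j\lfloor2^{-j}x\rfloor$, coordinatewise. Let $\mathcal F$ consist of the vectors
$$\ell^{d/2-2}e_x\qquad(x\in\ell\mathbb Z^d),$$
$$\ell^{d/2-2}(2^j/\ell)^{-1/8}(e_x-e_{\pi_{j+1}x})\qquad(x\in2^j\mathbb Z^d,\ 1\le2^j<\ell).$$
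Let $\mathcal F_Q$ consist of those with $x$ in the cube $Q$. By telescoping, each $e_x$ with $x\in Q$ is a combination of vectors of $\mathcal F_Q$ with total absolute coefficient at most $\Lambda=C\ell^{2-d/2}$. By (5),
$$\sum_{f\in\mathcal F_Q}|Gf|^{32}\le C\sum_{1\le 2^j\le\ell}(2^j/\ell)^{4-d}\le C. \tag{6}$$

For $S\subset\mathbb T_n$, let $A^S$ be the principal submatrix of $A$ on $\mathbb T_n\setminus S$.

**Proposition 3.** *For large $n$, uniformly in $\mu$ and $S$,*
$$\log Z(A^S)\le\sigma N+C'|S|,$$
*where $C'$ does not depend on $n$, and $\sigma$ is as follows:*

- *for $d\le3$, $\sigma=C\ell^{-d}$, where $\ell\ge2$ is any power of two with $\varepsilon\ell^{2-d/2}\le1$;*
- *for $d=4$, $\sigma=e^{-c/\varepsilon}$;*
- *for $d\ge5$, $\sigma=e^{-c/\varepsilon^2}$.*

*Proof.* Let $B=A^S\oplus(2d+\mu)I_S$. Then $Z(A^S)\le Z(B)$ by Jensen's inequality, and $\det B\ge\det A$ by the Hadamard–Fischer inequality. Put
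$$H=\big(A^2+\ell^{-4}+(B^2-A^2)_+\big)^{1/2},$$
where the subscript denotes the positive part of a symmetric matrix. Then $H\succeq B$, and $|H^{-1}f|^2\le2|Gf|^2$ for every $f$. The matrix $B^2-A^2$ has rank at most $4|S|$ and norm at most $C$. Therefore
$$\log Z(A^S)\le\log Z(H)+\log\frac{\det H}{\det A}\le\log Z(H)+\tfrac12\sum_k\log\big(1+(\ell^2\lambda_k)^{-2}\big)+C|S|\log\ell.$$
By (4), it remains to bound $\log Z(H)$.

For $d\le3$, apply Lemma 2 with the family above and $p=16$. Since $\varepsilon\Lambda\le C$, (6) gives $\log Z(H)\le CM$.

For $d=4$ take $\ell=e^{1/\varepsilon}$, and for $d\ge5$ take $\ell=e^{1/\varepsilon^2}$. Parseval's identity gives $|Ge_x|^2\le b$ for large $n$, with $b=C/\varepsilon$ and $b=C$ respectively. Apply Lemma 2 with
$$\Lambda^2=2e^2b,\qquad\mathcal F=\{e_x/\Lambda\},\qquad p=\lfloor(5\varepsilon^2\Lambda^2)^{-1}\rfloor.$$
This gives $\log Z(H)\le e^p\cdot Ne^{-2p}=Ne^{-p}$. ∎

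## 4. Depinning

For $d\le3$, take the largest admissible $\ell$ in Proposition 3. In every dimension put
$$a=5\varepsilon\sqrt\sigma.$$
We prove $F^*\le7a$, which gives the upper bounds in both theorems. The next lemma is our version of the static inequality of [DS1].

**Lemma 4.** *There is $c_*=c_*(\varepsilon)>0$ such that the following holds for large $n$. Let $J$ be a cube of side $n-1$. With probability at least $1-e^{-\sigma N}$, every $u$ with $|u|_\infty\le ae^{\sqrt n}$ satisfies*
$$\operatorname{avg}_J\Delta u\ge0\quad\Longrightarrow\quad\operatorname{avg}_J\big(\Delta u+\varepsilon g(u)+6a\big)^+\ge c_*.$$

*Proof.* Identify $J$ with $\mathbb T_n\setminus S$, where $|S|\le dn^{d-1}$. Let $\mu=e^{-\sqrt n}$ and $B=A^S$. On $J$ we have
$$\Delta u=-Bu+\mu u+\beta,\qquad\beta_x=\sum_{y\sim x,\ y\notin J}u_y,\qquad|\mu u|_\infty\le a.$$
Suppose $u$ violates the implication, and put
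$$r=(\Delta u+\varepsilon g(u)+6a)^+,\qquad f=a\lfloor\beta/a\rfloor-a\lfloor r/a\rfloor+4a.$$
Then $\beta-r+3a\le f<\beta-r+5a$. Hence $Bu>\varepsilon g(u)+f$ at every site of $J$.

Let $w$ minimise the energy of the equation $Bw=\varepsilon g(w)+f$ over $\{w\le u\}$. If $w_x=u_x$, then $(Bw)_x\ge(Bu)_x$, so lowering $w_x$ would lower the energy. Thus $w<u$ everywhere, and $w$ is a stable solution.

The column sums of $B$ are nonnegative. So, provided $c_*\le a$,
$$\varepsilon\operatorname{avg}_Jg(w)=\operatorname{avg}_J(Bw-f)\le\operatorname{avg}_J(Bu-f)\le\operatorname{avg}_J(-\Delta u+\mu u+r-3a)\le-a.$$
For a fixed $f$, by (3) and Proposition 3, such a stable solution exists with probability at most
$$e^{2\sigma N}e^{-|J|a^2/(2\varepsilon^2)}\le e^{-4\sigma N}.$$

It remains to count the possible $f$. The vector $\lfloor\beta/a\rfloor$ has at most $(Ce^{\sqrt n})^{2dn^{d-1}}=e^{o(N)}$ possible values. The vector $\lfloor r/a\rfloor$ has nonnegative integer entries with sum at most $c_*N/a$. It therefore has at most $\binom{N+\lfloor c_*N/a\rfloor}N\le e^{\sigma N}$ possible values if $c_*$ is small. A union bound finishes the proof. ∎

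**Proof that $F^*\le7a$.** Fix $F\ge7a$. In this proof constants may also depend on $F$, $\varepsilon$ and $\Gamma$.

Let $T$ be a large power of two, and work on the torus of side $T^3$. Choose a power of two $n\in[\log^3T,2\log^3T]$. By Borel–Cantelli, almost surely for all large $T$, the conclusion of Lemma 4 holds in every cube $J$ of side $n-1$ in this torus. It applies to all functions bounded by $T^2$.

We use two elementary facts. First, if $J$ minimises $\operatorname{avg}_Ju$ among all translates, then $\operatorname{avg}_J\Delta u\ge0$. Second, the discrete heat semigroup satisfies
$$|\nabla e^{t\Delta}f|_\infty\le Ct^{-1/2}|f|_\infty. \tag{7}$$

*Step 1: a subsolution below zero.* Put $m^2=T^{-1/2}$ and $b=\sqrt T\log^2T$. By energy minimisation, choose a solution $z$ of
$$\Delta z+\varepsilon g(z)=m^2(z+b).$$
The maximum principle gives $|z+b|_\infty\le C\sqrt T\log T$, so $-2b\le z\le0$. Integrating (7) against $e^{-m^2t}$ gives $|\nabla z|_\infty\le Cm^{-1}\log T$. Hence $m^2z$ oscillates by $o(1)$ on every cube $J$.

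Suppose that $\min m^2(z+b)<-F$. On a cube minimising $\operatorname{avg}_Jz$ we then have $\Delta z+\varepsilon g(z)+6a<0$ everywhere, contradicting Lemma 4. Therefore
$$\Delta z+\varepsilon g(z)+F\ge0.$$

*Step 2: motion.* Let $w(t)$ solve the evolution equation on the torus with $w(0)=z$. By Step 1 and comparison, $\dot w\ge0$. For $t\le T$, the maximum principle, Duhamel's formula and (7) give
$$|w(t)|_\infty\le CT\log T,\qquad|\nabla w(t)|_\infty\le C\sqrt T\log T.$$
If $J$ minimises $\operatorname{avg}_Jw(t)$, Lemma 4 gives $\operatorname{avg}_J\dot w=\operatorname{avg}_J\dot w^+\ge c_*$. So $\min_J\operatorname{avg}_Jw(t)$ grows at rate at least $c_*$. With the gradient bound, this yields
$$w_x(t)\ge c_*t-C\sqrt T\log^4T\qquad\text{for all }x\text{ and }t\le T.$$

The torus solution started from $0$ lies above $w$. By (2), it differs from the solution of (1) by $o(1)$ for $|x|\le T$ and $t\le T$. Taking $t\in[T/2,T]$ shows that almost surely $\liminf_t u_x(t)/t\ge c_*$ for every $x$. ∎

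## 5. Pinning

### 5.1 Least barriers

From now on $A=-\Delta+n^{-2}$ on $\mathbb T_n$. A *torus barrier* for $X$ is a function $u\ge0$ with $-Au+X(u)\le0$.

Barriers are closed under minima and pointwise limits, so a least barrier exists whenever some barrier does. If the $X_x$ grow sublinearly, large constants are torus barriers.

**Lemma 5.** *Let the $X_x$ be i.i.d. continuous functions of sublinear growth, and let $u^{(n)}$ be the least torus barrier. Either $X$ almost surely has a barrier on $\mathbb Z^d$, or $u^{(n)}_0\to\infty$ in probability.*

*Proof.* If the second alternative fails, then with positive probability $u^{(n)}_0$ is bounded along a random subsequence. Nonnegativity and the inequality
$$\sum_{y\sim x}u_y\le(2d+1)u_x-X_x(u_x)$$
propagate this boundedness to every site. A subsequential limit is a barrier on $\mathbb Z^d$. The same compactness shows that existence of a barrier is a Borel event. This event is translation invariant, so it has probability one. ∎

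Let $W_x=g_x+\xi_x$, as in Section 2. The next lemma lets us add the height-independent force $\xi$ at no cost. It combines stabilisation of a subcritical divisible sandpile (see [LMPU]) with a shift of the environment, similar to an argument in [RSZ].

**Lemma 6.** *Let $F>0$. If $\varepsilon W+2F$ almost surely has a barrier, then so does $\varepsilon g+F$.*

*Proof.* Let $\zeta^{(n)}$ be the least torus barrier for $-\varepsilon\xi-F$. The residual $A\zeta^{(n)}+\varepsilon\xi+F$ vanishes where $\zeta^{(n)}>0$, and is at most $\varepsilon|\xi_x|+F$ at the other sites. Its mean is at least $F$. Hence
$$F\le\mathbb E\big[\varepsilon|\xi_0|+F;\ \zeta^{(n)}_0=0\big].$$
By Lemma 5, $-\varepsilon\xi-F$ almost surely has a barrier on $\mathbb Z^d$. The least one, $\zeta$, depends only on $\xi$.

If $u$ is a barrier for $\varepsilon W+2F$, then $u+\zeta$ is a barrier for $\varepsilon\tilde g+F$, where $\tilde g_x=g_x(\cdot-\zeta_x)$. By independence and stationarity, $\tilde g$ has the law of $g$. ∎

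It now suffices to prove the lower bounds of Theorems A and B for every $F$ that satisfies the following.

**Standing assumption.** $F>0$, and $\varepsilon W+F$ does not almost surely have a barrier.

Let $u$ be the least torus barrier for $\varepsilon W+F$. It lies below a constant barrier with all moments finite, which justifies the expectations below. Put
$$h=W(u),\qquad S=\{x:u_x=0\},\qquad r=Au-\varepsilon h-F.$$
Minimality gives $r=0$ off $S$. On $S$ we have $0\le r_x\le\varepsilon|W_x(0)|$. By Lemma 5,
$$u_0\to\infty\text{ in probability},\qquad\mathbb E|S|=o(N),\qquad\mathbb Er_0^2=o(1). \tag{8}$$
By translation invariance $\mathbb E(Au)_0=n^{-2}\mathbb Eu_0\ge0$. Hence
$$F\ge-\varepsilon\,\mathbb Eh_0-o(1). \tag{9}$$

Moreover, the restriction of $u$ to $\mathbb T_n\setminus S$ is a *stable* solution of $A^Su=\varepsilon W(u)+F$. Otherwise, by Perron–Frobenius, the Hessian would have a negative eigenvalue with an eigenvector $\nu\ge0$. Then $u-t\nu$ would be a smaller barrier for small $t>0$.

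By (9), our task is to show that $\mathbb Eh_0$ is sufficiently negative.

### 5.2 A nearly admissible competitor biases the force

Let $\rho=1-R\ge0$, and fix $s_0\in(0,1]$ such that $\rho>0$ on $(0,s_0]$.

Call $Q\subset\mathbb T_n$ **$\kappa$-fragile** if there is $v:\mathbb T_n\to(0,\infty)$ such that $v>u$ off $Q$, $v_x<u_x$ for some $x$, and
$$\big(-Av+\varepsilon W(v)+F\big)_x<\kappa\,\rho(v_x-u_x)\quad\text{whenever }v_x\le u_x. \tag{10}$$
Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function.

**Lemma 7.** *Suppose a fixed set $Q$ is $\kappa$-fragile with probability at least $1/2$. Put $K=\kappa\sqrt{2|Q|}/\varepsilon$. Then*
$$\mathbb Eh_0\le-\frac{\varphi(K+2)}{4\sqrt{|Q|}}.$$

*Proof.* The torus is fixed throughout.

*Step 1: discretisation.* For $\delta=1/j$, let $u^\delta$ be the least torus barrier with values in $\delta\mathbb N_0$. We claim that $u^\delta\to u$ almost surely as $j\to\infty$.

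The least barrier is monotone in the force, so it is continuous outside a countable set of forces. Changing the force amounts to translating $\xi$, which preserves null sets. By Fubini's theorem, the least barrier is almost surely continuous at the given $F$. For $\eta>0$, rounding up the least barrier at force $F+\eta$ gives a grid barrier at force $F$ once $\delta$ is small. Since $u^\delta\ge u$, the claim follows.

*Step 2: Gaussian truncation.* For a deterministic grid function $q$, let
$$Y_q=\frac1{\sqrt{2|Q|}}\sum_{x\in Q}\big(g_x(q_x)-\xi_x\big).$$
This is a standard Gaussian variable, and
$$\operatorname{Cov}(W_x(y),Y_q)=-\frac{\mathbf 1_Q(x)\,\rho(y-q_x)}{\sqrt{2|Q|}}.$$
Therefore the family of fields
$$W^t_x(y)=W_x(y)+(Y_q-t)\frac{\mathbf 1_Q(x)\,\rho(y-q_x)}{\sqrt{2|Q|}},\qquad t\in\mathbb R,$$
is independent of $Y_q$. Note that $W^{Y_q}=W$.

The field $W^t$ is nonincreasing in $t$, while $W^t(q)$ does not depend on $t$. So the set of $t$ for which $q$ is the least grid barrier for $\varepsilon W^t+F$ is a lower half-line. Its endpoint $\tau_q\in[-\infty,\infty]$ is independent of $Y_q$. Thus
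$$\mathbb P(u^\delta=q)=\mathbb E\Phi(\tau_q),\qquad\mathbb E[Y_q;\,u^\delta=q]=-\mathbb E\varphi(\tau_q).$$

For every $\tau$,
$$\Phi(\tau)-\Phi(\tau-K)\le\tfrac14\Phi(\tau)+\frac{\varphi(\tau)}{\varphi(K+2)}.$$
For $\tau\ge K+2$ the first term suffices. For $\tau\le K+2$ the second suffices, because $\Phi/\varphi$ is increasing. Summing over $q$ gives
$$\mathbb P\big(\tau_{u^\delta}\le Y_{u^\delta}+K\big)\le\frac14-\frac{\mathbb EY_{u^\delta}}{\varphi(K+2)}. \tag{11}$$

*Step 3: fragility.* Suppose $Q$ is fragile with competitor $v$. Round $v$ to a grid function $v^\delta$, and put $q=u^\delta$. All inequalities required of $v$ are strict. So for small $\delta$, the function $\min(q,v^\delta)$ is a grid barrier for $\varepsilon W^{Y_q+K}+F$ that differs from $q$. Hence $\tau_q\le Y_q+K$.

Let $\delta\to0$ in (11). Fatou's lemma and dominated convergence give $\mathbb EY_u\le-\varphi(K+2)/4$. Finally, $\mathbb EY_u=\sqrt{|Q|/2}\;\mathbb Eh_0$, by translation invariance and $\mathbb E\xi_x=0$. ∎

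### 5.3 Dimensions one, two and three

Let $\alpha_0\in(0,1]$ be a small constant, chosen in Step 5. Let $\ell$ be the largest power of two such that
$$\alpha:=\varepsilon\ell^{2-d/2}\le\alpha_0.$$
Then $\alpha\ge\alpha_0/4$. Once $\alpha_0$ is fixed,
$$\alpha\ell^{-2}=\varepsilon\ell^{-d/2}\asymp\varepsilon^{4/(4-d)}.$$
We may therefore assume $F\le\alpha\ell^{-2}$.

**Proposition 8.** *For a suitable $\alpha_0$, small $\varepsilon$ and large $n$, each dyadic cube of side $\ell$ is $C\ell^{-2}$-fragile with probability at least $1/2$.*

Given this, Lemma 7 applies with $K=C/\alpha$, which is bounded. Then (9) gives $F\ge c\,\varepsilon\ell^{-d/2}$, and Theorem A follows.

*Proof.* Constants in this proof do not depend on $\alpha_0$. Recall that $G=(A+\ell^{-2})^{-1}$ and that there are $M=N/\ell^d$ cubes. Define the norms
$$\|v\|=N^{-1/2}|v|,\qquad[v]=\Big(\frac1M\sum_Q\max_Qv^2\Big)^{1/2}\ge\|v\|.$$

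*Step 1: linear estimates.* We first show
$$[v]\le C\ell^2\|(A+\ell^{-2})v\|. \tag{12}$$
Take a cutoff $\chi_Q$ equal to one on $Q$ and supported in the tripled cube, with first and second differences bounded by $C/\ell$ and $C/\ell^2$. By (5),
$$\max_Q|v|\le C\ell^{2-d/2}\,|(A+\ell^{-2})(\chi_Qv)|.$$
Square and sum over $Q$. The commutator terms are controlled by $\ell^{-1}|\nabla v|+\ell^{-2}|v|\le C|(A+\ell^{-2})v|$. This proves (12).

Let $X=W(0)$, a vector of independent $N(0,2)$ variables. By (6),
$$\mathbb E\max_Q|GX|^{32}\le\Lambda^{32}\sum_{f\in\mathcal F_Q}\mathbb E\langle Gf,X\rangle^{32}\le C\Lambda^{32}.$$
So $[\varepsilon GX]$ has mean at most $C\alpha$. By (12), it is a $C\alpha M^{-1/2}$-Lipschitz function of $X$. Gaussian concentration gives
$$\mathbb P\big([\varepsilon GX]>(C+t)\alpha\big)\le e^{-ct^2M}\qquad(t>0). \tag{13}$$

*Step 2: the least barrier is close to a smooth function.* Put
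$$z=GAu=\varepsilon Gh+G(F+r),\qquad w=u-z.$$
Then $\ell^2Aw=z$.

For each possible contact set $S$, apply (3) on its complement, conditionally on the fields indexed by $S$. Sum over $|S|\le\eta N$, where $\eta=\eta(\varepsilon)>0$ is small enough that $\sum_{|S|\le\eta N}e^{C'|S|}\le e^M$. Proposition 3 and (8) give, uniformly in Borel sets $E$,
$$\mathbb P(h\in E)\le e^{CM}\,\mathbb P(X\in E)+o(1).$$
By (13) with a large constant $t$, we get $[\varepsilon Gh]\le C\alpha$ with probability $1-o(1)$. The same bound holds for $[G(F+r)]$, by (8) and (12). So with probability $1-o(1)$,
$$[z]\le C_1\alpha,\qquad w\in\mathcal W:=\{v:[\ell^2Av]\le C_1\alpha\}.$$

*Step 3: enumeration through the Laplacian.* We claim that $\mathcal W$ has a deterministic $C\alpha$-net $\mathcal N\subset\mathcal W$ for the norm $[\cdot]$, with $|\mathcal N|\le e^{CM}$.

Let $\Pi$ be the spectral projection of $A$ onto $[0,\ell^{-2}]$. By (12), $[(1-\Pi)v]\le C\alpha$ for $v\in\mathcal W$, and $[v]\le C\|v\|$ on the range of $\Pi$.

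In the norm $\|\cdot\|$, the set $\Pi\mathcal W$ lies in an ellipsoid with semi-axes $C_1\alpha/(\ell^2\lambda_k)\ge C_1\alpha$. By volume comparison and (4), this ellipsoid is covered by at most
$$\prod_{\lambda_k\le\ell^{-2}}\frac3{\ell^2\lambda_k}\le e^{CM}$$
balls of radius $C_1\alpha$. For each ball that meets $\Pi\mathcal W$, choose one point of $\mathcal W$ projecting into it. This proves the claim.

*Step 4: competitors.* Choose a smooth function on the unit cube that is a nondecreasing function of the distance $t$ from the centre. Require it to be constant for $t\le0.1$ and for $t\ge0.4$, bounded below by $-s_0/2$, and equal to a positive multiple of $1-(4t)^{-2}$ near $t=1/4$.

This function vanishes only at $t=1/4$. Its Laplacian there is negative, since the Laplacian of $-t^{-2}$ is $-2(4-d)t^{-4}$.

Rescale it to each dyadic cube to obtain $\psi:\mathbb T_n\to\mathbb R$. For some constant $c_0\in(0,1)$, all large $\ell$ and then all large $n$:

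- $\psi\ge c_0$ on the inner boundary of each cube;
- $\psi\le-c_0$ somewhere in each cube;
- $\psi\ge-s_0+c_0$ and $-\ell^2A\psi\le1/c_0$ everywhere;
- $-\ell^2A\psi\le-c_0$ wherever $|\psi|\le c_0$.

For each $q\in\mathcal N$, choose by energy minimisation a stable solution $v^q$ of
$$(A+\ell^{-2})(v^q-q-\psi)=\varepsilon W(v^q).$$
Put $z^q=v^q-q-\psi=\varepsilon GW(v^q)$. Apply (3), Proposition 3 and (13), and take a union bound over $\mathcal N$. With probability $1-o(1)$, we have $[z^q]\le C\alpha$ *simultaneously for all* $q\in\mathcal N$.

*Step 5: conclusion.* On the events of Steps 2 and 4, choose $q\in\mathcal N$ with $[q-w]\le C\alpha$, and write $v=v^q$. The error function
$$E_x=|z_x|+|z^q_x|+|q_x-w_x|+\ell^2|(Aq)_x|$$
satisfies $[E]\le C\alpha$. By Chebyshev's inequality, we can fix $\alpha_0\le c_0/4$ so small that $\max_QE\le c_0/4$ on at least nine tenths of the cubes. On such a cube,
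$$|v-u-\psi|\le c_0/4,$$
$$\ell^2\big(-Av+\varepsilon W(v)+F\big)=-\ell^2A\psi-\ell^2Aq+z^q+\ell^2F\le-\ell^2A\psi+c_0/2. \tag{14}$$
In particular, $v>u$ on the inner boundary of the cube, and $v<u$ somewhere inside.

Suppose $v_x\le u_x$ at a site of this cube. Then $\psi_x\le c_0/4$, and there are two cases.

- If $\psi_x\ge-c_0$, the right side of (14) is negative.
- If $\psi_x<-c_0$, then $u_x-v_x\in[3c_0/4,s_0]$. So $\rho(v_x-u_x)\ge c$, while the right side of (14) is at most $2/c_0$.

In both cases (10) holds with $\kappa=C\ell^{-2}$. If also $\min_Qu>s_0$, then $v>0$ on $Q$. Replacing $v$ by $u+1$ outside $Q$ then shows that $Q$ is fragile.

By (8), $\min_Qu>s_0$ with probability $1-o(1)$. By translation invariance, each cube is therefore fragile with probability at least $9/10-o(1)$. ∎

### 5.4 Dimensions four and higher

Call $x\notin S$ *marked* if $|g_x(u_x-s_0)-g_x(u_x)|>1/\varepsilon$. Let
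$$p_\varepsilon=\mathbb P\big(|g_0(-s_0)-g_0(0)|>1/\varepsilon\big),$$
which tends to $0$ with $\varepsilon$.

Apply Lemma 1 for each of the $2^N$ possible contact sets. Hadamard's inequality bounds the determinant in the numerator by $\prod_x(2d+1+\varepsilon|g_x'(0)|)$. The denominator satisfies
$$\det A^S\ge(2d+1)^{-|S|}\det A\ge c^N.$$
By Cauchy–Schwarz, the probability that at least $N/10$ sites are marked is at most $C^Np_\varepsilon^{N/20}$. For small $\varepsilon$ this tends to zero.

Together with (8), this shows that with probability at least $9/10-o(1)$, the origin is unmarked and $u_0>s_0$. On that event take $v_0=u_0-s_0$, and $v=u+1$ elsewhere. Then
$$\big(-Av+\varepsilon W(v)+F\big)_0\le(2d+1)s_0+2d+1<C\rho(s_0).$$
So $\{0\}$ is $C$-fragile. Lemma 7 with $K=C/\varepsilon$, together with (9), gives $F\ge e^{-C/\varepsilon^2}$. This completes the proof of Theorem B. ∎
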